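\documentclass[11pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bC}{\mathbf C}
\newcommand{\rr}{\mathfrak r}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Vol}{Vol}

\title{Homotopy classes of foliations of bounded mean curvature\\ on closed Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

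\begin{document}
\maketitle

\begin{abstract}
We ask which homotopy classes of hyperplane fields on a closed oriented Riemannian $n$-manifold contain a codimension one foliation whose mean curvature lies below a fixed bound. For $n\le7$ only finitely many do, and the normal fields of these foliations obey an optimal a priori H\"older estimate. For $n\le 9$ finiteness holds among foliations without small closed transversals, in particular among real-analytic foliations. For $n\ge10$ the opposite is true: on every such manifold one bound suffices to realize all homotopy classes, even without small closed transversals.

\medskip\noindent\emph{Key words:} foliation, mean curvature, homotopy class, Euler class, minimal cone.
\end{abstract}

\section{Introduction}

Let $(M^n,g)$ be a closed connected oriented Riemannian manifold, $n\geq2$. All hyperplane fields below are transversely oriented, and all foliations are smooth, transversely oriented and of codimension one. We write $\nu$ for the unit normal of a foliation $\F$ and $H=\dv\nu$ for the mean curvature of its leaves. The \emph{homotopy class} of $\F$ is that of its tangent hyperplane field.

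By a theorem of W.~Thurston \cite{Th76}, every homotopy class contains a foliation. Geometric conditions change this. On a $3$-manifold the taut foliations, those with $H=0$ for some metric, have only finitely many Euler classes \cite{Th86} and homotopy classes \cite{KM}. D.~Bolotov showed that a foliation of a $3$-manifold with sufficiently small $|H|$ is taut \cite{B1}. For an arbitrary bound on $|H|$ he obtained the following result.

\begin{theorem}[\cite{Bol}]\label{bol}
Let $M^3$ be irreducible, with $\Vol(M)\le V_0$, $\inj(M)\ge i_0$ and sectional curvature $|K|\le K_0$. Then the real Euler class of a foliation with $|H|\le H_0$ satisfies $\|e(\F)\|_{L^2}\le C(V_0,i_0,K_0,H_0)$. In particular, only finitely many Euler classes occur.
\end{theorem}

This raises the question whether a bound on $H$ leaves only finitely many homotopy classes. Theorem \ref{bol} does not decide it even for $n=3$, where infinitely many classes have zero Euler class. We show that the answer depends on the dimension. Denote by $\rho(\F)$ the largest $\rho\le\inj(M)$ such that no open ball of radius $\rho$ contains a closed transversal of $\F$. This number is always positive.

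\begin{theorem}[Main theorem]\label{main}
Let $(M^n,g)$ be a closed connected oriented Riemannian manifold.
\begin{enumerate}
\item Let $n\le7$, $\Vol(M)\le V_0$, $\inj(M)\ge i_0$ and $|K|\le K_0$. There is $C=C(i_0,K_0,H_0)$ such that every foliation with $|H|\le H_0$ satisfies
\[
\|\nu\|_{C^{0,1/2}}\le C ,
\]
and its real Euler class is represented by a form of pointwise norm at most $C$. These foliations lie in at most $e^{CV_0}$ homotopy classes.
\item Let $n\le 9$. For all $H_0,\rho_0>0$ the foliations with $|H|\le H_0$ and $\rho(\F)\ge\rho_0$ lie in finitely many homotopy classes.
\item Let $n\ge10$. There are $H_0,\rho_0>0$, depending only on $(M,g)$, such that \emph{every} homotopy class of hyperplane fields contains a foliation with $|H|\le H_0$ and $\rho(\F)\ge\rho_0$.
\end{enumerate}
\end{theorem}

If $\chi(M)=0$ and $b_1(M)>0$, then part 3 produces infinitely many homotopy classes, and for odd $n$ infinitely many Euler classes. A real-analytic foliation has no null-homotopic closed transversal \cite{Hae}, so it satisfies $\rho(\F)=\inj(M)$. In this category no hypothesis on $\rho$ is needed.

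\begin{corollary}\label{an}
If $n\le9$, the real-analytic foliations of $(M^n,g)$ with $|H|\le H_0$ lie in finitely many homotopy classes, for each $H_0$. For every $n\ge10$ this fails on the standard flat torus $T^n$.
\end{corollary}

\begin{remark}
Part 1 contains Theorem \ref{bol} without irreducibility, although our constant is not explicit. The exponent $1/2$ is optimal, as the foliations $dy=\lambda^{-1/2}\sin(\lambda y)\,dx$, $\lambda\in2\pi\mathbb N$, of a flat torus show. We do not know whether the hypothesis on $\rho$ in part 2 can be dropped for $n=8,9$.
\end{remark}

\begin{remark}
Part 1 uses the stable Bernstein theorem, whose case $n=7$ is the recent preprint \cite{HLW}. For $n\geq4$, parts 2 and 3 and Corollary \ref{an} are independent of that theorem.
\end{remark}

\begin{remark}
The number $10$ arises as follows. A sequence of foliations with bounded $H$ can degenerate along a submanifold $Y$ of codimension $8$, where the limit looks like the Simons cone. Using the Bombieri--De Giorgi--Giusti graph, we place arbitrarily curved foliations on $Y$ at no cost in mean curvature. These carry infinitely many homotopy classes once $\dim Y\ge2$.
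\end{remark}

\section{Background material}

\subsection{Homotopy classes of hyperplane fields}\label{hom}

We identify hyperplane fields with unit vector fields, and with nowhere zero $1$-forms up to positive factors. Let $n\ge4$ and fix a unit field $\nu_0$. The Pontryagin--Thom construction assigns to a generic unit field $\nu$ the link $\{\nu=-\nu_0\}$, together with an isomorphism of its normal bundle with $\nu_0^\perp$. It identifies the set of homotopy classes with the abelian group $\mathcal G$ of cobordism classes of such links. The homology class of the link defines an epimorphism
\begin{equation}\label{G}
\mathcal G\to H_1(M;\Z)
\end{equation}
whose kernel has at most $|\pi_n(S^{n-1})|=2$ elements. Since $\chi(M)=0$, the unit tangent bundle carries a closed $(n-1)$-form $\Psi$ with integral $1$ over each fibre. The real Poincar\'e dual of the link is $\pm([\nu^*\Psi]-[\nu_0^*\Psi])$. Hence \emph{a family of unit fields meets finitely many homotopy classes if the classes $[\nu^*\Psi]\in H^{n-1}(M;\R)$ are bounded.}

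\begin{theorem}[Meigniez \cite{Mei}]\label{mei}
If $n\ge4$ and $\chi(M)=0$, then $M$ has a foliation all of whose leaves are dense.
\end{theorem}

\subsection{Minimal hypersurfaces}\label{min}

We write $A$ for the second fundamental form. A \emph{Jacobi field} on a minimal hypersurface of $\R^n$ is a solution of $\Delta f+|A|^2f=0$.

\begin{theorem}[Stable Bernstein theorem \cite{dCP,FS,Pog,CL,CLMS,Maz,HLW}]\label{sb}
For $n\le7$, a complete connected two-sided stable minimal immersed hypersurface of $\R^n$ is a hyperplane.
\end{theorem}

A \emph{minimizing boundary} is the boundary of a perimeter minimizing subset of $\R^n$. Its singular set has dimension at most $n-8$. It is a hyperplane if $n\le7$, if it lies in a half-space, or if it is a Lipschitz graph \cite{Giu}. Its regular part is connected \cite{BG}.

\begin{theorem}[Simon \cite{Si87}]\label{smp}
If a minimizing boundary lies in the closure of one side of another, then the two are equal or disjoint.
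\end{theorem}

A non-flat minimizing cone $\bC\subset\R^8$ has a smooth connected link, on which the first eigenvalue of $-\Delta-|A|^2$ is at most $-6$ \cite{Sim}.

\begin{theorem}[Hardt--Simon \cite{HS}]\label{hs}
Each side of $\bC$ contains a minimizing boundary $S$, unique up to dilation. It is smooth and meets every ray from $0$ in that side once and transversally. As $\lambda\to0$, $\lambda S\to\bC$ smoothly away from $0$.
\end{theorem}

We call the hypersurfaces $\lambda S$ the \emph{Hardt--Simon leaves} of $\bC$. For $x=(x',x'')\in\R^4\times\R^4$ put $Q(x)=|x'|^2-|x''|^2$. The Simons cone $\bC_0=\{Q=0\}$ is minimizing \cite{BDG}.

\begin{theorem}[Bombieri--De Giorgi--Giusti \cite{BDG}]\label{bdg}
Let $U^R$ solve the minimal surface equation in $B_R\subset\R^8$ with boundary values $|x|Q$. Along a sequence $R\to\infty$, the functions $U^R$ converge locally smoothly to an entire solution $U$. It is $O(4)\times O(4)$-invariant, odd under $x'\leftrightarrow x''$, and satisfies $U\ge|x|Q$ on $\{Q\ge0\}$.
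\end{theorem}

\subsection{Leaves as almost minimizing boundaries}\label{alm}

Fix $(M,g)$, $H_0$ and a small $\rho_0$. Call $\F$ \emph{admissible} if $|H|\le H_0$ and $\rho(\F)\ge\rho_0$. Let $L_x$ be the leaf through $x$ of the restriction of an admissible $\F$ to $B(x,\rho_0)$. A leaf that meets a flow box in two plaques gives rise to a closed transversal. Therefore $L_x$ is properly embedded, and it bounds a domain $E$ of the ball with outer normal $\nu$. As in \cite{Sol}, the divergence theorem for $\nu$ gives
\[
\operatorname{Per}(E;W)\le\operatorname{Per}(E';W)+H_0\Vol(E\triangle E')\qquad\text{if }E\triangle E'\Subset W\Subset B(x,\rho_0).
\]
For a suitable constant $C$ the density ratio
\[
\Theta(x,s)=e^{Cs}\,\frac{\operatorname{Area}(L_x\cap B(x,s))}{\omega_{n-1}s^{n-1}},\qquad 0<s\le\rho_0/2,
\]
is nondecreasing in $s$. It lies between $1$ and a constant $\Theta_{\max}$ independent of $\F$.

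A \emph{blow-up} is a sequence of admissible foliations $\F_j$, viewed in normal coordinates at points $x_j$ and magnified by factors tending to infinity. Suppose $y_j\to y$ in these coordinates. By compactness and regularity for almost minimizers \cite[Part III]{Mag}, a subsequence of $L_{y_j}$ converges to a minimizing boundary through $y$, which we call a \emph{limit leaf}. The convergence holds for the area measures, in the local Hausdorff sense, and in $C^1$ near regular points.

Two limit leaves along the same subsequence are equal or disjoint. Indeed, since regular parts are connected, the limit is unchanged if $L_{y_j}$ is replaced by the leaf of $\F_j|_{B(x_j,\rho_0/2)}$ through $y_j$. Two such leaves do not cross, so Theorem \ref{smp} applies.

\section{Preliminary results}

\subsection{The oscillation scale of the normal field}

\begin{definition}
Fix $i_0\le\inj(M)$. Let $\rr(x)$ be the largest $s\le i_0/2$ such that any two values of $\nu$ on $B(x,s)$ differ by at most $1/100$, after parallel transport along the shortest geodesic.
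\end{definition}

The function $\rr$ is positive and $1$-Lipschitz. Choose a cover of bounded multiplicity by balls $B(x_i,\rr(x_i)/10)$, and patch the radially parallel extensions of the vectors $\nu(x_i)$ by a partition of unity. This gives a smooth unit field $\tilde\nu$, homotopic to $\nu$, with
\begin{equation}\label{tilde}
|\tilde\nu-\nu|\le1/10,\qquad|\nabla\tilde\nu|\le C/\rr .
\end{equation}

The next lemma adapts Solomon's Lipschitz estimate for minimal foliations \cite{Sol}.

\begin{lemma}\label{graph}
There are $\e_n,C_n>0$ with the following property. Suppose that $|K|\le\e_n$, $\inj\ge1/\e_n$, $|H|\le1$ and $\rr\ge1$ everywhere. Then, in a harmonic chart at any point, the nearby plaques are graphs over a disc of fixed radius with $C^{1,1/2}$-norm at most $C_n$. Moreover $\|\nu\|_{C^{0,1/2}}\le C_n$.
\end{lemma}

\begin{proof}
In the chart the metric is $C^{1,1/2}$-close to the Euclidean one \cite{Pet}, and after a rotation $\nu$ is nearly vertical on the unit ball. So the plaques near the centre are disjoint graphs of small slope over a disc of radius $1/2$. Each graphing function solves a uniformly elliptic equation $\dv a(x,f,\nabla f)=b$, with one fixed $a\in C^{1,1/2}$ and with $|b|\le C$. The gradient H\"older estimate and then the $W^{2,p}$ estimates \cite[Chapters 13 and 9]{GT} bound $f$ in $C^{1,1/2}$ on a smaller disc.

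The difference $v>0$ of two such functions solves a uniformly elliptic linear equation $\dv(\mathbf a\nabla v+\mathbf cv)=b'$, with $\mathbf a,\mathbf c$ bounded in $C^{0,1/2}$ and $|b'|\le C$. The gradient estimate and the Harnack inequality \cite[Chapter 8]{GT} on a small disc $D_s(x)$ give
\[
|\nabla v(x)|\le C\Big(s^{-1}\sup_{D_s(x)}v+s\Big)\le C\big(s^{-1}v(x)+s\big).
\]
Taking $s=c\sqrt{v(x)}$ we get $|\nabla v|\le C\sqrt v$. Thus $\nu$ is $1/2$-H\"older both along the plaques and along vertical lines.
\end{proof}

\begin{lemma}\label{dens}
There are $\eta_0,c_0>0$ such that, for admissible $\F$ and $s\le c_0$,
\[
\text{\rm(a)}\ \ \Theta(x,s)\le1+\eta_0\ \Rightarrow\ \rr(x)\ge c_0s;\qquad
\text{\rm(b)}\ \ \rr(x)\ge s/c_0\ \Rightarrow\ \Theta(x,s)<1+\eta_0 .
\]
\end{lemma}

\begin{proof}
If (a) fails, there is a sequence with $\Theta(x_j,s_j)\to1$ and $\rr(x_j)/s_j\to0$. Blow up at scale $\rr(x_j)$. The limit leaf through $0$ has density ratios $1$, so it is a hyperplane. Every other limit leaf lies in a half-space and is a parallel hyperplane. By $C^1$ convergence, a subsequence of $\nu_j$ tends to a constant uniformly on compact sets. This contradicts the definition of $\rr(x_j)$.

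Now fix $\eta_0$. If (b) fails, there is a sequence with $\rr(x_j)/s_j\to\infty$ and $\Theta(x_j,s_j)\ge1+\eta_0$. Blow up at scale $s_j$. The limit leaf through $0$ is a Lipschitz graph, hence a hyperplane. So $\Theta(x_j,s_j)\to1$, a contradiction.
\end{proof}

\subsection{Minimizing boundaries on one side of a cylindrical cone}

Let $\bC\subset\R^8$ be a non-flat minimizing cone and $S$ a Hardt--Simon leaf. Points of $\R^8\times\R$ are written $(x,z)$.

\begin{lemma}\label{jac}
{\rm(a)} A positive Jacobi field $f$ on $\bC\setminus\{0\}$ satisfies $-3f\le\langle x,\nabla f\rangle\le-2f$.

{\rm(b)} A positive Jacobi field on $S\times\R$ does not depend on $z$.
\end{lemma}

\begin{proof}
The positive Jacobi fields equal to $1$ at a base point form a compact convex set. By the Krein--Milman theorem it suffices to treat an extreme point $f$. By the Harnack inequality, a dilate of $f$ in case (a), or a $z$-translate in case (b), is at most a constant times $f$. By extremality it is a multiple of $f$.

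In case (a) this gives $f=|x|^\gamma\phi$, where $\phi$ is the first eigenfunction of the link. Then $\gamma(\gamma+5)\le-6$, that is, $-3\le\gamma\le-2$. In case (b) it gives $f=e^{az}\phi$, with $\phi>0$ and $\Delta\phi\le-a^2\phi$ on $S$. Hence $a^2\int\chi^2\le\int|\nabla\chi|^2$ for all $\chi\in C_c^\infty(S)$. Since $S$ has polynomial area growth, $a=0$.
\end{proof}

Let $N$ be the unit normal of $S$ for which the Jacobi field $\zeta(p)=\langle p,N(p)\rangle$ is positive. Near infinity $S$ is the graph of a positive function $h_1$ over $\bC$, and $\lambda S$ is the graph of $h_\lambda(x)=\lambda h_1(x/\lambda)$. Normalized blow-downs of $\zeta$ and of $h_1$ subconverge to positive Jacobi fields on $\bC$. So Lemma \ref{jac}(a) gives
\begin{equation}\label{asy}
\langle p,\nabla\log\zeta\rangle\ge-3.1\ \text{ for large }|p|,\qquad
2\le\frac{\partial\log h_\lambda(x)}{\partial\log\lambda}\le5\ \text{ for large }|x|/\lambda .
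\end{equation}
Also $|A|+|\nabla\log\zeta|\le C/|p|$ on $S$.

For strictly stable and strictly minimizing cones, the next statement is due to Edelen and Sz\'ekelyhidi \cite{ES}, following Simon \cite{Si21}. We cannot assume strictness, so we give a proof. As in \cite{ES}, the barriers are slowly varying Hardt--Simon leaves. Step 4 imitates the proof of the Carleson estimate in \cite{CFMS}.

\begin{proposition}\label{liou}
A minimizing boundary $\Sigma\subset\R^9$ disjoint from $\bC\times\R$ is the product of a Hardt--Simon leaf with $\R$.
\end{proposition}

\begin{proof}
Choose $S$ on the same side as $\Sigma$, and define a continuous function $u$ on $\Sigma$ by $x\in e^{u(x,z)}S$. We must show that $u$ is constant.

\emph{Step 1: a mean curvature formula.} Let $\mathcal L=\Delta+2\langle\nabla\log\zeta,\nabla\cdot\rangle$ on $S$. For a function $T$ on $S\times\R$, consider the hypersurface $\{(e^{T}p,z)\}$ at a point where $|T|\le1/2$ and $|p||DT|\le1/2$. Put $\zeta'=\zeta/(1+\langle p,\nabla T\rangle)$. The vector $N'=N-\zeta'(\nabla T+e^TT_z\partial_z)$ is normal to this hypersurface. Its product with the second derivative of the parametrization in a direction $X=(\xi,\eta)\in T_pS\times\R$ is
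\[
e^T\big[A(\xi,\xi)+\zeta'D^2T(X,X)+O(\zeta|DT|^2)|X|^2\big].
\]
The tangent vector whose projection to $T_pS\times\R$ is a unit vector $(\xi_0,\eta)$ has length $1+O(\zeta^2|DT|^2)$. It corresponds to
\[
\xi=e^{-T}\xi_0-(\zeta'/\zeta)\big(e^{-T}\langle\nabla T,\xi_0\rangle+T_z\eta\big)p^\top .
\]
Take the trace, using $\operatorname{tr}A=0$ and $A(p^\top,\cdot)=-d\zeta$. We find that the mean curvature vector is a positive multiple of $N'$ times
\begin{equation}\label{mc}
e^{-2T}\mathcal LT+T_{zz}+O\big(|DT|^2+|p||DT||D^2T|\big).
\end{equation}

By \eqref{asy}, $\mathcal L|p|^2=14+4\langle p,\nabla\log\zeta\rangle\ge1$ for $|p|\ge R_*$, with $R_*$ large. Solve $\mathcal L\psi_0=1$ on $\{|p|\le3R_*\}$, take a regularized maximum of $\psi_0$ and a large multiple of $|p|^2-4R_*^2$, and add a constant. We obtain a smooth $\psi\ge0$ on $S$ with $\mathcal L\psi\ge1$ and $|\nabla^i\psi|\le C|p|^{2-i}$ for $i=0,1,2$. Fix $\Lambda\ge2$ with $\Lambda^2/8>1+\sup\psi/|p|^2$, and put
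\[
\mathcal Z(z,R)=\Sigma\cap\big(\{|x|\le2R\}\times[z-2\Lambda R,z+2\Lambda R]\big),\qquad
\mathcal A(z,R)=\mathcal Z(z,R)\cap\{|x|\ge R/2\}.
\]

\emph{Step 2: for each $\mu>0$ there is $\delta(\mu)>0$ with the following property. If $u\ge a$ on $\mathcal Z(z_0,R)$ and $u\ge a+\mu$ on $\mathcal A(z_0,R)$, then $u\ge a+\delta$ at all points $(x,z_0)\in\Sigma$ with $|x|\le R/2$. The same holds for $-u$.}

We may assume $a=0$ and $z_0=0$. On $D=\{|p|\le R,\ |z|\le\Lambda R\}\subset S\times\R$ put
\[
T=\delta\Big(1+\frac{\psi(p)-z^2/8}{R^2}\Big),
\]
with $\delta$ so small that $|T|<\min(\mu,1/2)$. Consider the compact set of points $(e^up,z)\in\Sigma$ with $(p,z)\in D$ and $|u|\le1/2$. It lies in $\mathcal Z(0,R)$. If the assertion fails, $u-T$ has a negative minimum $-\tau$ on this set. At a minimum point $0\le u<T<1/2$. There $|p|<R$, since otherwise $u\ge\mu$, and $|z|<\Lambda R$, since otherwise $T<0$. So $\Sigma$ touches the hypersurface defined by $T-\tau$ from the side to which $N'$ points. But there \eqref{mc} is at least $\delta R^{-2}(e^{-1}-1/4-C\delta)$, which is positive for small $\delta$. This contradicts the maximum principle. For $-u$ use $-T$.

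\emph{Step 3: a logarithmic bound.} Suppose $\mathcal Z(z,R)$ contains a point where $e^u/R$ is sufficiently small. By compactness and Theorem \ref{smp}, on a shell twice as wide and long as $\mathcal A(z,R)$, the set $\Sigma$ is a graph over $\bC\times\R$. The graphing function $h$ is positive and has small scale invariant $C^2$-norm. The Harnack inequality for $h$ and $h_\lambda$, together with \eqref{asy}, bounds the oscillation of $u$ on $\mathcal A(z,R)$ by a constant. If there is no such point the bound is trivial, because $e^u\le C|x|$.

The function $|x|^2-(z-z_0)^2$ is strictly subharmonic on $\Sigma$. So if $(x_0,z_0)\in\Sigma$, then $\Sigma$ meets $\{|x|=R',\ |z-z_0|\le2R'\}$ for every $R'\ge|x_0|$. Let $R$ be large, and let $u_R$ be any value of $u$ on $\mathcal A(0,R)$. Chaining dyadic shells, we get
\begin{equation}\label{log}
|u(x,z)-u_R|\le C_1\log(2R/|x|)\qquad\text{on }\Sigma\cap B_R .
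\end{equation}

\emph{Step 4: $u$ is bounded.} Suppose that $m_0=u-u_R$ is large at a point $(x_0,z_0)\in\Sigma\cap B_{R/2}$. Given $(x_k,z_k)$ with $m_k=u(x_k,z_k)-u_R$, define $R_k$ by $C_1\log(4R/R_k)=m_k-1$. As long as $\mathcal Z(z_k,R_k)\subset B_R$, \eqref{log} gives $|x_k|<R_k/2$, and $u-u_R\le m_k-1$ on $\mathcal A(z_k,R_k)$. By Step 2 for $-u$, a maximum point $(x_{k+1},z_{k+1})$ of $u$ on $\mathcal Z(z_k,R_k)$ has $m_{k+1}\ge m_k+\delta(1)$. Hence $\sum R_k\le CRe^{-m_0/C_1}$.

If $m_0$ exceeds a constant independent of $R$, the process therefore stays in $B_R$ forever and $m_k\to\infty$. This contradicts the continuity of $u$. The same argument bounds $u_R-u$. So the oscillation of $u$ on $\Sigma\cap B_{R/2}$ is bounded independently of $R$.

\emph{Step 5: $u$ is constant.} Suppose $m=\inf u<m'=\sup u$, and let $\mu$ be small. Choose points of $\Sigma$, at heights $z$ and $z'$, where $u<m+\delta(\mu)$ and $u>m'-\delta(\mu)$ respectively. By Step 2, for large $R$ there is a point of $\mathcal A(z,R)$ with $u<m+\mu$ and a point of $\mathcal A(z',R)$ with $u>m'-\mu$. The Harnack inequality for $h-h_{e^m}\ge0$ and \eqref{asy} give $m'-m-\mu\le C\mu$. This is false for small $\mu$.
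\end{proof}

\subsection{Necks}

Let $n\le9$, let $\F$ be admissible, and put $\delta_0=10^{-6}$. Given $\eta>0$ and $t\le\eta^2$, call a point $y$ \emph{$t$-pinched} if
\[
\Theta(y,\eta t)\ge1+\eta_0\qquad\text{and}\qquad\Theta(y,t/\eta)-\Theta(y,\eta t)\le\eta .
\]
The first paragraph of the next proof is the cone splitting for disjoint minimizers of Chodosh, Mantoulidis and Schulze \cite{CMS}.

\begin{lemma}\label{neck}
The following holds for all sufficiently small $\eta$. Let $y,y'$ be $t$-pinched, with $t\le d(y,y')\le10t$. Let $\ell$ be the geodesic through them in $B(y,2000t)$, and $\tau$ the radially parallel extension of its unit tangent at $y$. Then every $x\in B(y,1000t)$ with $\dist(x,\ell)\ge\delta_0t$ satisfies
\[
\Theta(x,\eta t)<1+\eta_0,\qquad\rr(x)\ge\eta t,\qquad|\langle\nu(x),\tau\rangle|\le\delta_0 .
\]
\end{lemma}

\begin{proof}
Take counterexamples with $\eta_j\to0$ and blow up at $y_j$ at scale $t_j$. The limit leaves $\Sigma$ through $0$ and $\Sigma'$ through $y'\ne0$ are non-flat cones with these vertices. We claim that $\Sigma$ is invariant under translation along $y'$. This is clear if $\Sigma=\Sigma'$. Otherwise $\Sigma'$ lies on one side of $\Sigma$, and its blow-down $\Sigma'-y'$ equals $\Sigma$ by Theorem \ref{smp}. By scaling, all the translates $\Sigma+sy'$, $s>0$, lie on that side. So the normal component $f$ of $y'$ is a Jacobi field of one sign, homogeneous of degree $0$. If $f\not\equiv0$, then $f$ has no zeros on the regular part. Testing its equation with $\chi^2/f$ gives $\int|A|^2\chi^2\le\int|\nabla\chi|^2$ for all $\chi$ compactly supported in the regular part of the link. The singular set has zero capacity, so $A=0$, a contradiction. Thus $f\equiv0$, which proves the claim.

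It follows that $n=9$ and $\Sigma=\bC\times\R y'$. By Proposition \ref{liou}, every limit leaf is tangent to $y'$ and smooth off the line $\R y'$. This applies to the limit of $L_{x_j}$ at $\lim x_j$. Hence $\langle\nu(x_j),\tau\rangle\to0$, and $\Theta(x_j,ct_j)<1+\eta_0$ for some fixed $c>0$ and all large $j$. By monotonicity and Lemma \ref{dens}(a), all three conclusions hold for large $j$. This is a contradiction.
\end{proof}

\subsection{The Bombieri--De Giorgi--Giusti graph}

Let $\Gamma\subset\R^8\times\R$ be the graph of the function $U$ from Theorem \ref{bdg}, and let $e$ be the vertical unit vector. The function $w=(1+|\nabla U|^2)^{-1/2}$ is a positive Jacobi field on $\Gamma$. The linearization of the minimal surface operator at $U$ is
\[
LZ=\dv\big(w\nabla Z-w^3\langle\nabla U,\nabla Z\rangle\nabla U\big).
\]

\begin{lemma}\label{U}
\begin{enumerate}
\item[\rm(a)] If $|x_j|\to\infty$, a subsequence of $(\Gamma-U(x_j)e)/|x_j|$ converges to $S_0\times\R$, where $S_0$ is $\bC_0$ or one of its Hardt--Simon leaves. The convergence is smooth away from $\{x=0\}$.
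\item[\rm(b)] We have $|x||A_\Gamma|\le C$, and $\langle\nabla U,\nabla Q\rangle>0$ for $|x|\ge R_0$, with some constant $R_0$.
\item[\rm(c)] The quantities $w$, $|x||\nabla_\Gamma w|$ and $U\langle\nabla_\Gamma w,e\rangle$ tend to $0$ as $|x|\to\infty$.
\item[\rm(d)] The function $w$ is a uniform limit on $\R^8$ of functions $LZ$ with $Z\in C_c^\infty(\R^8)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By symmetry assume $U(x_j)\ge0$. Since $U\le|x|Q$ on $\{Q\le0\}$, the rescaled subgraphs subconverge to a perimeter minimizer contained in $\{Q\ge0\}\times\R$. Its boundary contains $\lim(x_j/|x_j|,0)$. Now apply Theorem \ref{smp} and Proposition \ref{liou}.

(b) The curvature bound follows from (a). For the second claim it suffices, again by (a), to check that $\nabla Q$ crosses a Hardt--Simon leaf in $\{Q>0\}$ in the direction away from the cone. By uniqueness the leaf is $O(4)\times O(4)$-invariant. Near $x''=0$ write it as $|x'|=a(t)$, $t=|x''|$. Minimality reads
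\[
\big(a^3t^3a'/\sqrt{1+a'^2}\,\big)'=3a^2t^3\sqrt{1+a'^2},
\]
so $a'\ge0$. Transversality to rays gives $ta'<a$, so this description is global. The product of the normal $(1,-a')$ with $\nabla Q=2(a,-t)$ is positive.

(c) The first two limits follow from (a). For the third we show that
\begin{equation}\label{star}
\langle x,\nabla U\rangle\ge U\qquad\text{on }\{Q\ge0\}.
\end{equation}
Write $|x'|=r\cos\phi$ and $|x''|=r\sin\phi$. The minimal surface operator applied to $rG(\phi)$ is a positive multiple of
\[
6G+6G'\cot2\phi+(G+G'')\frac{1+G^2}{1+G^2+G'^2}.
\]
For $G=R^2\cos2\phi$ this is at most $-6G$ where $G>0$. So $R^2Q/|x|$ is a supersolution on $B_R\cap\{Q>0\}$. It agrees with $U^R$ on the boundary of this domain, because $U^R$ is odd. Hence it lies above $U^R$, and comparison of radial derivatives gives $\langle x,\nabla U^R\rangle-U^R\ge0$ on $\partial B_R\cap\{Q\ge0\}$. This difference vanishes on $\bC_0$ and solves the linearized equation, which has no zero order term. The maximum principle and the limit $R\to\infty$ give \eqref{star}. Therefore
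\[
|U\langle\nabla_\Gamma w,e\rangle|\le\big|\langle x/|x|,w\nabla U\rangle\big|\cdot|x|\,\big|\langle\nabla_\Gamma\log w,e\rangle\big| .
\]
Both factors are bounded, the second by the Harnack inequality. Take a sequence as in (a). If $S_0=\bC_0$, the first factor tends to $0$. Otherwise $w/w(x_j)$ subconverges to a positive Jacobi field on $S_0\times\R$, and the second factor tends to $0$ by Lemma \ref{jac}(b).

(d) By (c), $w\in C_0(\R^8)$. By the Hahn--Banach theorem it suffices to show that a finite signed measure annihilating all $LZ$ vanishes. Since $L$ is symmetric and elliptic, such a measure is $f\,dx$, with $f$ smooth, $f\in L^1(\R^8)$ and $Lf=0$. Equivalently $\dv_\Gamma(w^2\nabla_\Gamma f)=0$, and $fw$ is a Jacobi field in $L^1(\Gamma)$. As $\Gamma$ has bounded curvature, $fw$ is bounded, so it lies in $L^2(\Gamma)$. For cutoff functions $\chi$ of large balls,
\[
\int_\Gamma\chi^2w^2|\nabla_\Gamma f|^2\le4\int_\Gamma f^2w^2|\nabla_\Gamma\chi|^2\to0 .
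\]
So $f$ is constant. Being integrable, it is zero.
\end{proof}

\subsection{Cutting off the graph}

Put $U_\e(x)=\e U(x/\e)$. We join the level sets of $U_\e$ to those of $Q$ with uniformly bounded curvature.

\begin{lemma}\label{cut}
Given $r_2>0$, there are $r_1\in(0,r_2)$ and $C$ with the following property. For all small $\e$ there are a smooth function $V$ on $\R^8$ and an increasing diffeomorphism $v$ of $\R$ such that:
\begin{enumerate}
\item[\rm(a)] $V=U_\e$ on $B_{r_1}$, $V=v\circ Q$ outside $B_{r_2/2}$, and $|v^{-1}\circ V|\le r_2^2$ on $B_{r_2}$;
\item[\rm(b)] $\langle\nabla V,\nabla Q\rangle>0$ for $|x|\ge R_0\e$, and the level sets of $V$ have $|A|\le C$ on $\{r_1\le|x|\le r_2\}$;
\item[\rm(c)] as $\e\to0$, $v^{-1}\to0$ in $C^\infty_{\rm loc}(\R)$, and the graph of $V$ tends to $\bC_0\times\R$ smoothly on compact subsets of $\{x\ne0\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
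By scaling it suffices to treat one large $r_2$. Let $P=|x'|^2|x''|^2$. Away from $0$, the smooth $O(4)\times O(4)$-invariant functions are the smooth functions of $(P,Q)$, and $\partial/\partial Q$ is a positive multiple of $\nabla Q$. We regard $U_\e$ as a function of $(P,Q)$.

By Lemma \ref{U}(b) and the bound $|U_\e|\ge\e^{-2}|x||Q|$, the function $v_0(t)=U_\e(1,t)$ is an increasing diffeomorphism of $\R$. For the same reasons, the equation $U_\e(P,q)=v_0(t)$ defines a smooth function $q(P,t)$ outside the box $\{P<1/2,\ |t|<1/2\}$. It has the sign of $t$, and $q_t>0$. By Lemma \ref{U}(a), the level set of $U_\e$ through $(1,t)$ converges to the cone or Hardt--Simon leaf through that orbit, uniformly for $|t|\le2$. These limits are transverse to $\nabla Q$. Hence, for $P\le2$ and $|t|\le2$ outside the box, $q$, $q_P$ and $q_{PP}$ are bounded and $(P,q)$ stays away from $(0,0)$, uniformly in $\e$.

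Choose $\kappa>0$, independent of $\e$, with $|q|\le\kappa|t|$ for $P\le2$ and $1\le|t|\le2$. Let $\chi_0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
\tilde q=\chi q+(1-\chi)\kappa t,\qquad\chi=\chi_0(P)\chi_0(|t|).
\]
Then $\tilde q_t=\chi q_t+(1-\chi)\kappa+\chi_t(q-\kappa t)>0$. Set $V=U_\e$ on $\{P\le1,\ |U_\e|\le v_0(1)\}$; this set contains a fixed ball $B_{r_1}$. Elsewhere define $V$ by $V(P,\tilde q(P,t))=v_0(t)$. Put $v(t)=v_0(t/\kappa)$.

Then $V=v\circ Q$ outside the compact set $\{P\le2,\ |Q|\le2\kappa\}$, and $|v^{-1}\circ V|\le2\kappa$ on it. This gives (a). Part (b) follows from $\tilde q_t>0$ and the bounds on $q$. Finally, the graph of $U_\e$ tends to $\bC_0\times\R$ by Lemma \ref{U}(a). So $q(P,v_0^{-1}(s))\to0$ locally smoothly in $(P,s)$ for $P\ge1/2$. Taking $P=1$ gives $v_0^{-1}\to0$, and (c) follows from the formula for $\tilde q$.
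\end{proof}

\section{Proof of Main Theorem}

\subsection{The a priori estimate for $n\le7$}

We claim that $\rr\ge c(i_0,K_0,H_0)>0$. The argument is a blow-up of the kind used in \cite{MPR} for foliations with leaves of constant mean curvature.

If the claim fails, take $(M_j,g_j,\F_j)$ with $\min\rr=\rr(x_j)\to0$, and rescale so that $\rr(x_j)=1$. The pointed manifolds subconverge in $C^{1,1/2}$ to $\R^n$, and $H_j\to0$ uniformly. By Lemma \ref{graph}, a subsequence of $\nu_j$ converges locally uniformly to a unit field $\nu$ with $\dv\nu=0$ weakly. This field is not constant, because $\rr(x_j)=1$. By the same lemma, each point of $\R^n$ is the centre of a minimal graph of fixed size orthogonal to $\nu$.

Two such graphs are tangent wherever they meet, so by the Hopf lemma they coincide near any common point. They therefore assemble into complete two-sided immersed minimal hypersurfaces. These are calibrated by the closed form $\iota_\nu\mathrm{vol}$, hence stable. By Theorem \ref{sb} they are hyperplanes. Being disjoint they are parallel, so $\nu$ is constant. This contradiction proves the claim.

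After a fixed rescaling, Lemma \ref{graph} now gives the H\"older estimate. By \eqref{tilde}, the connection induced on $\tilde\nu^\perp\cong T\F$ has bounded curvature, so its Euler form is bounded. Finally, choose a sufficiently fine net of at most $CV_0$ points in $M$. Divide the unit sphere at each of these points into a bounded number of sets of diameter less than $1$. If two of our normal fields lie in the same set at every point of the net, they are nowhere opposite, hence homotopic. This proves part 1. \qed

\subsection{Finiteness for $n\le9$}

By part 1 we may assume $n\ge4$. Let $\F$ be admissible and put $\Omega=\tilde\nu^*\Psi$. This form is closed, and $|\Omega|\le C\rr^{1-n}$ by \eqref{tilde}. By subsection \ref{hom}, it suffices to bound $\int_M\Omega\wedge\alpha$ independently of $\F$ for each closed $1$-form $\alpha$.

We use induction on the density, in the spirit of \cite{NV}. For $n=9$ the pointwise bound on $\Omega$ does not suffice, because $\dist(\cdot,\ell)^{-8}$ is not integrable near a line $\ell$. We use instead that a certain degree stays constant as one descends through the scales of a neck.

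\begin{definition}
Let $s\le c_0$. A smooth $1$-form $\alpha$ is a \emph{$(\vartheta,N)$-form at scale $s$} if
\begin{enumerate}
\item $\supp\alpha$ has diameter at most $Ns$, and $|\alpha|\le N/s$;
\item $\rr\ge s$ on $\supp d\alpha$;
\item $\Theta(\cdot,s)\le\vartheta$ on the $s$-neighbourhood of $\supp\alpha$.
\end{enumerate}
\end{definition}

A fixed closed form is a $(\Theta_{\max},N)$-form at scale $c_0$, with $N$ independent of $\F$. So part 2 is a consequence of the following statement.

\begin{proposition}
Every $(\vartheta,N)$-form satisfies $|\int_M\Omega\wedge\alpha|\le C(\vartheta,N)$, where the constant does not depend on the scale or on the admissible foliation.
\end{proposition}

\begin{proof}
If $\vartheta\le1+\eta_0$, then $\rr\ge c_0s$ on $\supp\alpha$ by Lemma \ref{dens}(a), and the pointwise bound on $\Omega$ gives the result. Fix a small $\eta\le c_0$ as in Lemma \ref{neck}. By induction, we may assume the proposition for $\vartheta'=\max(\vartheta-\eta,1+\eta_0)$ and all $N$.

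Let $\alpha$ be a $(\vartheta,N)$-form at scale $s$, let $W$ be the $s$-neighbourhood of its support, and put $\sigma=\eta^2s$. We take $\eta$ so small that balls of radius $2000\sigma$ are Euclidean up to relative errors much smaller than $\delta_0$. For $t\le\sigma$ set
\[
T_t=\{y\in W:\ \Theta(y,\eta t)\ge\vartheta'\}.
\]
The points of $T_t$ are $t$-pinched, and $T_{t/2}\subset T_t$. By Lemma \ref{dens}(b), $\rr<t$ on $T_t$. Hence $T_t$ is empty for small $t$, and $d\alpha=0$ within distance $200\sigma$ of $T_\sigma$.

A \emph{neck} is a triple $(y,y',t)$ with $y,y'\in T_t$ and $t\le d(y,y')\le10t$. Necks exist only if $n=9$. By Lemma \ref{neck}, $T_t\cap B(y,1000t)$ lies within $\delta_0t$ of the axis $\ell$ of the neck.

\emph{Step 1: the degree of a neck.} Orient $\ell$, and trivialize the unit tangent bundle near $y$ by radial parallel transport. Let $\Psi_\tau$ be an $8$-form on $S^8$ with integral $1$, supported in a small cap around $\tau$ and obtained by rotating a fixed form. Then $\Psi-\Psi_\tau=d\Xi$ with $\Xi$ uniformly bounded. By Lemma \ref{neck} and \eqref{tilde}, the closed form $\tilde\nu^*\Psi_\tau$ on $B(y,1000t)$ is supported within $\delta_0t$ of $\ell$. Its integral $k$ over a cross-section is the degree of $\tilde\nu$ over $\tau$ on that cross-section. We call $k$ the degree of the neck.

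Suppose that $\beta$ is a $1$-form supported in $B(y,100t)$ and closed within $t/10$ of $\ell$. Then $\int\tilde\nu^*\Psi_\tau\wedge\beta=k\int_\ell\beta$, for the appropriate orientation of the cross-section. On $\supp d\beta$ we have $\rr\ge\eta t$, and so $|\tilde\nu^*\Xi|\le Ct^{-7}$. By the Stokes formula,
\begin{equation}\label{flux}
\Big|\int\Omega\wedge\beta-k\int_\ell\beta\Big|\le Ct^2\sup|d\beta| .
\end{equation}

\emph{Step 2: a neck $(y,y',\sigma)$ with $y$ within $100\sigma$ of $\supp\alpha$ has $|k|\le C(\vartheta)$.} Given a neck $(y,y',t)$, pass to a neck $(y_1,y_1',t/2)$ with $y_1\in B(y,2t)$, if one exists. Both $y_1$ and $y_1'$ lie within $\delta_0t$ of $\ell$. So the new axis is close to $\ell$, and we can orient it so that $\tau_1$ is close to $\tau$. The disc of radius $t$ centred at $y_1$ and orthogonal to the new axis is a cross-section of both necks. On its boundary $|\langle\tilde\nu,\tau\rangle|\le1/5$. Hence the two necks have the same degree.

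Repeat this as long as possible. The centres move by at most $4\sigma$ in total, and the process ends at some neck $(y,y',t)$. Then $T_{t/2}\cap B(y,2t)$ has diameter at most $t/2$. Consider the two balls of radius $t/2$ centred on $\ell$ at distance $t$ from $y$. One of them misses $T_{t/2}$. In the concentric ball of radius $t/4$ choose a compactly supported $\beta$, closed within $t/10$ of $\ell$, with
\[
\textstyle\int_\ell\beta=1,\qquad|\beta|\le C/t,\qquad|d\beta|\le C/t^2 .
\]
It is a $(\vartheta',C)$-form at scale $\eta t/2$. The induction hypothesis and \eqref{flux} bound $k$.

\emph{Step 3: decomposition of $\alpha$.} Write $T=T_\sigma$. Let $T^+$ be the union of $T$ and the segments $\ell\cap B(y,100\sigma)$ of all necks $(y,y',\sigma)$. For each such neck, $T^+\cap B(y,200\sigma)$ lies within $\sigma/10$ of $\ell$. Indeed, any segment meeting this ball is spanned by two points that are at least $\sigma$ apart and within $\delta_0\sigma$ of $\ell$.

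Choose a maximal $10\sigma$-separated subset of $T$, and enlarge it to a maximal $10\sigma$-separated subset $\{p_i\}$ of $T^+$. On $B(p_i,5\sigma)$ write $\alpha=df_i$ with $f_i(p_i)=0$. Take cutoff functions $\psi_i$ supported in these disjoint balls and equal to $1$ on $B(p_i,3\sigma)$. Put $\alpha'=\alpha-d\sum\psi_if_i$. Then $\int\Omega\wedge\alpha'=\int\Omega\wedge\alpha$ and $|\alpha'|\le CN/\sigma$. Moreover $\alpha'$ vanishes on the balls $B(p_i,3\sigma)$ and is supported within $10\sigma$ of $\supp\alpha$.

Consider the components $O$ of the open set
\[
\{\dist(\cdot,T^+)<\sigma\}\setminus\textstyle\bigcup_i\overline B(p_i,2\sigma)
\]
that meet both $T$ and $\supp\alpha'$. A point $y\in O\cap T$ forms a neck $(y,p_i,\sigma)$ with some $p_i\in T$. Each of the two points of its axis $\ell$ at distance $15\sigma$ from $y$ lies within $10\sigma$ of a point $p_j$, and $\overline B(p_j,2\sigma)$ cuts the tube of radius $1.1\sigma$ around $\ell$. Thus $O\subset B(y,30\sigma)$. Also $O$ contains the ball of radius $\sigma$ centred on $\ell$ midway between the two points $p_j$ adjacent to $y$. So there are at most $C(N)$ components $O$.

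Let $\chi$ be a cutoff function equal to $1$ within $\sigma/2$ of $T^+$ and supported at distance less than $\sigma$ from $T^+$, with $|d\chi|\le C/\sigma$. Let $\beta_O$ be $\chi\alpha'$ on $O$ and zero elsewhere. This form is smooth. Its differential equals $d\chi\wedge\alpha'$ on $O$, so it vanishes within $\sigma/2$ of $\ell$. By \eqref{flux} and Step 2, $|\int\Omega\wedge\beta_O|\le C(\vartheta,N)$.

The remainder $\alpha''=\alpha'-\sum_O\beta_O$ vanishes within $\sigma/2$ of $T$. Indeed, a point of that neighbourhood where $\alpha'\ne0$ lies in one of the components $O$, and $\chi=1$ there. Also $\rr\ge\eta\sigma$ on $\supp d\alpha''\subset\supp d\alpha\cup\bigcup\supp d\beta_O$. Therefore $\alpha''$ is a $(\vartheta',C(N))$-form at scale $\eta\sigma$, and the induction hypothesis completes the proof.
\end{proof}

\subsection{Foliations of a solid torus for $n\ge10$}

Let $\theta$ be the circle coordinate on $S^1\times D^{n-1}$. A nowhere zero $S^1$-invariant $1$-form equal to $d\theta$ near the boundary defines a map $D^{n-1}/\partial D^{n-1}\to S^{n-1}$. Its \emph{degree} is the sum of the indices of those zeros of the $D^{n-1}$-component at which the $d\theta$-component is negative.

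\begin{proposition}\label{torus}
Let $n\ge10$, and let $g$ be any metric on $S^1\times D^{n-1}$. There are $H_0,\rho_0>0$ such that for every $d\in\Z$ there is a foliation with the following properties. It is given by $d\theta$ on a fixed neighbourhood of the boundary. It is homotopic, relative to the boundary, to an invariant form of degree $d$. It satisfies $|H|\le H_0$ and has no closed transversal in a ball of radius $\rho_0$.
\end{proposition}

Topologically, we pull back a foliated interval bundle by a Morse function, as in the filling of holes in \cite{Mei}. The task is to control the mean curvature.

\begin{proof}
We first treat $d=k\ge0$. Constants $C$ are independent of $k$ and $\e$. Constants $C_k$, and the symbols $O(\cdot)$ and $o(1)$ for $\e\to0$, may depend on $k$.

\emph{Step 1: data independent of $k$.} Take a standard $S^{n-9}\times B^8$ in the interior of $D^{n-1}$ and put $Y=S^1\times S^{n-9}$. We work in the tube $Y\times B^8$, with points $(y,x)$. Apply a diffeomorphism isotopic to the identity relative to the boundary, and shrink $B^8$. By uniqueness of tubular neighbourhoods, we can arrange in this way that $g$ agrees along $Y\times\{0\}$ with a product metric $g_0=g_Y+dx^2$. Then $|g-g_0|\le C|x|$, and the two connections differ by a bounded tensor. So every hypersurface in the tube satisfies
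\begin{equation}\label{metric}
|H_g|\le C\big(1+|H_{g_0}|+|x||A_{g_0}|\big).
\end{equation}

Choose a function $F$ on $B^8$ that equals $Q$ near $0$, is a positive constant near the boundary, and has no critical point on $\{F=0\}$ except $0$. Choose $c>0$ so that $0$ is the only critical point in $\{|F|\le c\}$. Let $b\ge0$ be smooth, with $b(t)=0$ for $|t|\le c/2$ and $b(t)=1$ for $|t|\ge c$. The integrable form
\[
\omega_*=dF+b(F)\,d\theta
\]
equals $d\theta$ near the boundary of the tube and vanishes only on $Y\times\{0\}$. Choose $r_2$ with $r_2^2<c/2$ and $F=Q$ on $B_{r_2}$. Take $V$ and $v$ from Lemma \ref{cut}, and redefine $V=v\circ F$ outside $B_{r_2}$.

\emph{Step 2: a foliation of $Y\times\R$.} Since $n-9\ge1$, there is a function $f:S^{n-9}\to(-1/2,1/2)$ that has $0$ as a regular value and exactly $k$ critical points in $\{f<0\}$, all of them nondegenerate minima. The form $df+f\,d\theta$ has no zeros on $Y$. By the method of characteristics, the problem
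\begin{equation}\label{eik}
\partial_s\varphi=|d_y\varphi+\varphi\,d\theta|_{g_Y},\qquad\varphi(\cdot,0)=f,
\end{equation}
has a smooth solution for $|s|\le\sigma=\sigma(k)$, with $|\varphi|<1/2$ and $\partial_s\varphi>0$. Extend it to $Y\times\R$ so that $\partial_s\varphi>0$ everywhere and $\varphi=s$ for $|s|\ge1$. Let $\beta$ be a smooth function supported in $[-1,1]$, with $\beta(t)=t$ for $|t|\le1/2$.

The plaques of the foliation $d\varphi+\beta(\varphi)d\theta=0$ are graphs $s=h(y)$ with $|\nabla h|+|\nabla^2h|\le C_k$. By \eqref{eik},
\begin{equation}\label{unit}
|\nabla h|=1\qquad\text{where }|h|\le\sigma .
\end{equation}
Let $a(y)$ be the value of $\Delta h$ at $y$ for the plaque through $(y,0)$. It is a smooth function on $Y$, and every plaque satisfies $|\Delta h-a|\le C_k|h|$. By Lemma \ref{U}(d), choose $Z\in C^\infty_c(\R^8)$ with
\begin{equation}\label{corr}
\sup|a|\cdot\sup|LZ-w|\le1 .
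\end{equation}
Then choose $R_1\ge R_0$ such that $\supp Z\subset B_{R_1}$, and such that outside $B_{R_1}$ we have $w\le1/2$ and $w|\nabla^2h|\le1$ for all plaques.

\emph{Step 3: the foliation.} For small $\e$ put
\[
\tilde V(y,x)=V(x)+\e^2a(y)Z(x/\e),\qquad\Phi=\varphi(y,\tilde V),\qquad\hat\beta=\beta+(bv')\circ v^{-1},
\]
\begin{equation}\label{omega}
\omega=d\Phi+\hat\beta(\Phi)\,d\theta .
\end{equation}
Clearly $\omega\wedge d\omega=0$. By Lemma \ref{cut}(a) and (c), this form has the following description.
\begin{itemize}
\item Where $|x|\le r_2$ or $|V|\le1$, it is the pullback of $d\varphi+\beta(\varphi)d\theta$ under $(y,x)\mapsto(y,\tilde V)$. Its plaques there are $\{\tilde V=h(y)\}$.
\item Elsewhere it equals $v'(F)\,\omega_*$.
\end{itemize}

Let $\chi(x)$ be a cutoff function supported in $B_{r_2}$ and equal to $1$ near $0$. Consider the invariant form $\omega_0=\omega_*+\chi\,(df+f\,d\theta)$. It is a negative multiple of $d\theta$ exactly at $x=0$ over the $k$ minima of $f$ in $\{f<0\}$. Each of these zeros has index $+1$, so $\omega_0$ has degree $k$.

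For $|x|\le R_1\e$, the $Y$-components of $\omega$ and $\omega_0$ are both $df+f\,d\theta+O(\e)$. For $R_1\e\le|x|\le r_2$, both forms are positive on $\nabla Q$. For $|x|\ge r_2$, either both are positive on $\nabla F$, or they are positively proportional. Hence no convex combination of $\omega$ and $\omega_0$ has a zero. So $\omega$ defines a foliation in the required homotopy class. We extend it by $d\theta$ outside the tube.

By \eqref{omega}, in the tube this foliation is pulled back from the foliation $ds+\hat\beta(s)d\theta=0$ of $S^1\times\R$. We may cut off $\hat\beta$ outside the range of $\Phi$. The lift of that foliation to $\R\times\R$ is then given by a complete flow, so it has a first integral. Thus every closed transversal in the tube winds nontrivially around $S^1$. Each sufficiently small ball lies either in the tube or in a region foliated by $d\theta$. This gives $\rho_0$ independent of $k$.

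\emph{Step 4: the mean curvature.} We work with $g_0$. By \eqref{metric}, it suffices to prove
\begin{equation}\label{goal}
|H|+|x||A|\le C\qquad\text{for }\e\le\e(k).
\end{equation}

\emph{Case 1: $|x|\le R_1\e$.} Put $\xi=x/\e$. The plaque is the zero set of $G=\e U(\xi)+\e^2a(y)Z(\xi)-h(y)$. On it $h=O(\e)$, so \eqref{unit} applies and $\Delta h=a+O(\e)$. We have $\nabla_xG=\nabla U+\e a\nabla Z$ and $|\nabla_yG|^2=1+O(\e^2)$, where the error is measured in $C^1$ with respect to $(y,\xi)$. Since $U$ solves the minimal surface equation,
\[
\dv_x\frac{\nabla_xG}{|\nabla G|}=a\,LZ+O(\e),\qquad
\dv_y\frac{\nabla_yG}{|\nabla G|}=-aw+O(\e).
\]
By \eqref{corr}, $|H|\le1+O(\e)$. Also $|A|\le\e^{-1}|A_\Gamma|(\xi)+O(1)$. So \eqref{goal} follows from Lemma \ref{U}(b).

\emph{Case 2: $R_1\e\le|x|\le r_1$.} The plaque is the preimage of $\e\Gamma$ under $\pi(y,x)=(x,h(y))$. Let $J=(1-w^2+w^2|\nabla h|^2)^{-1/2}\le2$, with $w$ evaluated at $\xi=x/\e$. Differentiating $U_\e(x)-h(y)$ twice, we get
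\[
A=J\,\big(\pi^*A_{\e\Gamma}-w\nabla^2h\big).
\]
Let $E=e^\top/|e^\top|$, where $e^\top$ is the projection of $e$ to the tangent space of $\e\Gamma$. The plaque has an orthonormal frame of the following kind. Seven vectors are tangent to the level set of $U_\e$, and $d\pi$ maps them isometrically onto a basis of $E^\perp$ in that tangent space. One vector is mapped to $mE$, where $m=J|\nabla h|$. The remaining vectors are mapped to $0$. Since $\Gamma$ is minimal,
\[
|H|\le C+2|m^2-1|\,|A_{\e\Gamma}(E,E)|,\qquad
|x||A|\le C+C_k|m-1|\,|x|\,|A_{\e\Gamma}(E,\cdot)| .
\]
If $|h|\le\sigma$, then $m=1$ by \eqref{unit}, and \eqref{goal} follows. If $|h|\ge\sigma$, then $|U(\xi)|\ge\sigma/\e$, so $|\xi|\to\infty$ uniformly as $\e\to0$. Since $A_\Gamma(e^\top,\cdot)=\pm dw$, Lemma \ref{U}(c) gives
\[
|A_{\e\Gamma}(E,E)|=\frac{o(1)}{\e|U(\xi)|}\le\frac{o(1)}{\sigma},\qquad|x|\,|A_{\e\Gamma}(E,\cdot)|=o(1).
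\]
Again \eqref{goal} follows.

\emph{Case 3: $|x|\ge r_1$.} Where $|V|\le1$, the plaque is the preimage of the graph of $V$ under $\pi$. By Lemma \ref{cut}(c) it converges in $C^2$ to $Y\times\{F=0\}$, so $|A|\le C+o(1)$. Where $|V|\ge1$ and $|x|\le r_2$, the leaves are products of $Y$ with level sets of $V$, and Lemma \ref{cut}(b) applies. In the remaining region the foliation is that of the fixed form $\omega_*$. This proves \eqref{goal}.

\emph{Step 5: negative degrees.} Let $r$ be the radius in $D^{n-1}$. Start from the fixed foliation $\cos\psi(r)\,d\theta+\sin\psi(r)\,dr$, where $\psi$ decreases from $\pi$ near the centre to $0$ near the boundary. It has degree $1$ and equals $-d\theta$ on an inner solid torus. Apply Steps 1--4 there, with $\theta$ replaced by $-\theta$. This reflects the target sphere, so the result has degree $1-k$.
\end{proof}

\subsection{Realizing all homotopy classes}

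Let $n\ge10$. If $\chi(M)\ne0$ there are no hyperplane fields. Otherwise let $\F_0$ be a foliation with dense leaves, given by Theorem \ref{mei}. Use its normal field as $\nu_0$ in subsection \ref{hom}. The normal bundle of an embedded positive closed transversal $\gamma$ is canonically isomorphic to $T\F_0|_\gamma$, so $\gamma$ defines an element $\langle\gamma\rangle\in\mathcal G$. We claim that finitely many such elements generate $\mathcal G$.

The set of points reachable from a given point by positive transversals is nonempty, open and saturated, so it is all of $M$. Any loop is homotopic to a concatenation of positive and negative transverse arcs. Replace each negative arc by a positive arc with the same initial and final points. The loop becomes a positive closed transversal, and its homology class changes by a sum of classes of positive closed transversals. Hence $H_1(M;\Z)$ is generated by positive closed transversals $\gamma_1,\dots,\gamma_m$, with $m\ge1$. Let $\gamma_0$ run twice along $\gamma_1$. After a perturbation all the $\gamma_i$ are embedded and disjoint.

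Since $TM=\R\oplus T\F_0$, the tangent bundle of any link representing an element of $\mathcal G$ is stably framed. This gives a homomorphism from $\mathcal G$ to the framed cobordism group $\Omega_1^{\rm fr}=\Z/2$. A transversal receives the framing by its own tangent field, which represents the nonzero class. So $\langle\gamma_0\rangle-2\langle\gamma_1\rangle$ is a nonzero element of the kernel of \eqref{G}. This kernel has at most two elements, which proves the claim.

Choose disjoint tubular neighbourhoods $S^1\times D^{n-1}$ of $\gamma_0,\dots,\gamma_m$ on which $\F_0$ is given by $d\theta$. In the $i$-th of them insert the foliation of degree $d_i$ from Proposition \ref{torus}. The resulting foliation of $M$ represents $\sum d_i\langle\gamma_i\rangle$, which is an arbitrary element of $\mathcal G$. The upper bound on its mean curvature and the lower bound on $\rho$ do not depend on the $d_i$. This proves part 3 and completes the proof of Theorem \ref{main}. \qed

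\begin{proof}[Proof of Corollary \ref{an}]
The first assertion follows from part 2, since $\rho(\F)=\inj(M)$. For the second, carry out Steps 1--4 of Proposition \ref{torus} in $S^1\times D^{n-1}\subset S^1\times T^{n-1}$, using the Euclidean tubular neighbourhood of a round $S^{n-9}$. No preliminary diffeomorphism is then needed. The function $\Phi$ is constant near the boundary of the tube. Extend it by this constant, so that \eqref{omega} defines the foliation on all of $T^n$.

For each $k$, approximate $\Phi$ in $C^2$ by a trigonometric polynomial, and approximate $\hat\beta$ in $C^1$ by a polynomial near the range of $\Phi$. The form \eqref{omega} remains integrable and becomes real-analytic. If the approximation is close enough, the form has no zeros, its homotopy class is unchanged, and $|H|\le H_0+1$. Relative to $d\theta$, its image under \eqref{G} is $k[S^1]\in H_1(T^n;\Z)$. So these homotopy classes are pairwise distinct.
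\end{proof}

\end{document}
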